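# The countable chain condition is productive if and only if $\mathrm{MA}_{\aleph_1}$ holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that if $\mathrm{MA}_{\aleph_1}$ fails, then there is a ccc poset whose square is not ccc. Thus $\mathrm{MA}_{\aleph_1}$ is equivalent both to the productivity of the ccc and to the statement that every ccc poset is Knaster. The construction starts from any poset that is ccc in all finite powers but does not have stationary precaliber $\omega_1$ in the sense of Krueger. For each $k\ge1$ it produces a poset whose $k$-th power is ccc and whose $(k+1)$-st power is not. In particular, such posets exist under Krueger's axiom $\mathrm{PFA}(T^*)$.

## 1. Introduction

A poset is *powerfully ccc* if all its finite powers are ccc. As in [Kr], a poset $R$ has *stationary precaliber $\omega_1$* if for every stationary $W\subseteq\omega_1$ and every family $(r_\xi)_{\xi\in W}$ in $R$ there is a stationary $W'\subseteq W$ such that $\{r_\xi:\xi\in W'\}$ is centered. Replacing "centered" by "linked" defines *stationarily Knaster*.

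Let $\mathscr K_n$ be the statement that every uncountable subset of a ccc poset has an uncountable $n$-linked subset. Thus $\mathscr K_2$ says that every ccc poset is Knaster. Let $\mathscr C^2$ be the statement that the product of any two ccc posets is ccc. It is classical that
$$\mathrm{MA}_{\aleph_1}\Rightarrow\mathscr K_3\Rightarrow\mathscr K_2\Rightarrow\mathscr C^2 .$$
Whether $\mathscr K_2$ or $\mathscr C^2$ implies $\mathrm{MA}_{\aleph_1}$ are problems going back to work of Todorčević and Veličković in the 1980s; see [TV] and the survey [Ba].

### Previous results

Krueger [Kr] introduced the forcing axiom $\mathrm{PFA}(T^*)$ for an Aronszajn tree $T^*$ with no stationary antichain. He proved that it implies many consequences of PFA, including the P-ideal dichotomy and $\mathfrak p>\omega_1$. It is now also known to imply the nonexistence of weak Kurepa trees [LS], the mapping reflection principle and the open graph axiom [MP].

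Krueger also showed that $\mathrm{PFA}(T^*)$ yields a Knaster poset that is not stationarily Knaster [Kr, Theorem 4.13], whereas under $\mathrm{MA}_{\aleph_1}$ every ccc poset has stationary precaliber $\omega_1$ [Kr, Proposition 5.4]. He closed by suggesting that his axiom might bear on the two problems above.

The best previous results on those problems are the following.

* Todorčević and Veličković [TV] proved that $\mathrm{MA}_{\aleph_1}$ holds if and only if every uncountable ccc poset has an uncountable centered subset.
* Peng [P1] proved that $\mathscr K_3$ implies $\mathrm{MA}_{\aleph_1}$.
* $\mathscr C^2$ was known to fail under particular failures of $\mathrm{MA}_{\aleph_1}$, such as the existence of a Suslin tree (Kurepa), CH (Laver and Galvin [Ga]), or $\mathfrak b=\omega_1$ (Todorčević [T2]).
* Peng and Wu [PW2] showed that $\mathrm{MA}_{\omega_1}(S)[S]$, a candidate for separating $\mathscr K_2$ from $\mathrm{MA}_{\aleph_1}$, does not imply $\mathscr K_2$. Peng [P2, Question 1] asked whether $\mathrm{PFA}(S)[S]$ does.

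### New results

We solve both problems.

**Theorem A.** *The following are equivalent.*

1. $\mathrm{MA}_{\aleph_1}$.
2. *Every ccc poset has stationary precaliber $\omega_1$.*
3. *Every ccc poset is stationarily Knaster.*
4. *Every ccc poset is Knaster.*
5. *The product of any two ccc posets is ccc.*
6. *The square of every ccc poset is ccc.*
7. *The square of every ccc compact Hausdorff space is ccc.*

Theorem A follows from [TV] and the next theorem.

**Theorem B.** *Suppose that some powerfully ccc poset does not have stationary precaliber $\omega_1$. Then for every integer $k\geq1$ there is a poset $P$ of size $\aleph_1$ such that $P^k$ is ccc and $P^{k+1}$ is not.*

**Corollary C.** *If there is an Aronszajn tree with no stationary antichain, and in particular if $\mathrm{PFA}(T^*)$ holds, then the conclusion of Theorem B holds.*

**Corollary D.** *$\mathscr C^2$ and $\mathscr K_2$ fail after forcing with any Suslin tree. In particular, $\mathrm{PFA}(S)[S]$ refutes $\mathscr K_2$.*

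### Method

We define a colouring $c(\alpha,\beta)$ of pairs of countable ordinals by a finite recursion that passes an "instruction" down through a sequence of levels. An instruction survives a level only if it passes a test involving centered subsets of the given poset. Otherwise it is replaced by a fallback instruction.

Moore's oscillation theorem lets us prescribe the fallback instructions at finitely many levels. We cannot control the instruction inherited from higher levels. However, that instruction survives only on a union of boundedly many centered sets, so somewhere our instruction replaces it.

Several ingredients are borrowed. The finite closure sets come from Todorčević's function $\rho$ [T1]. Combining oscillation with Kronecker's theorem is Moore's idea [Mo], developed further by Peng and Wu [PW1]. The final passage from a colouring to posets follows Galvin [Ga].

**Notation.** For sets of ordinals, $a<b$ means that every element of $a$ is below every element of $b$. We use $\alpha<b$ and $a<\beta$ in the same way. The $j$-th element of $b$ is $b(j)$.

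## 2. Tools from walks on countable ordinals

### 2.1. Finite closures

By [T1] (see also [T3, Section 3.1]) there is a function $\rho:[\omega_1]^2\to\omega$ such that each set $\{\xi<\beta:\rho(\xi,\beta)\le n\}$ is finite and, for $\alpha<\beta<\gamma$,
$$\rho(\alpha,\gamma)\le\max\{\rho(\alpha,\beta),\rho(\beta,\gamma)\},\qquad \rho(\alpha,\beta)\le\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\}.$$
Put
$$B_n(\beta)=\{\beta\}\cup\{\xi<\beta:\rho(\xi,\beta)\le n\},\qquad \pi_n(\beta)=|B_n(\beta)|.$$
The finite sets $B_n(\beta)$ increase with $n$, and their union is $\beta+1$. The two inequalities give
$$\eta\in B_n(\beta)\ \Longrightarrow\ B_n(\eta)=B_n(\beta)\cap(\eta+1).\tag{1}$$
In particular, $\pi_n$ is injective on each set $B_n(\beta)$. For $\alpha<\beta$ let
$$w_n(\alpha,\beta)=\min\big(B_n(\beta)\setminus(\alpha+1)\big).$$
By (1),
$$\alpha<\eta\in B_n(\beta)\ \Longrightarrow\ w_n(\alpha,\beta)=w_n(\alpha,\eta).\tag{2}$$

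### 2.2. Moore's oscillation function

For $0<\beta<\omega_1$ fix a cofinal set $C_\beta\subseteq\beta$ such that $0\in C_\beta$ and $C_\beta\cap\gamma$ is finite for all $\gamma<\beta$. For $0<\alpha\le\beta$, the *walk from $\beta$ to $\alpha$* is the sequence $\beta=\beta_0>\dots>\beta_l=\alpha$ given by $\beta_{i+1}=\min(C_{\beta_i}\setminus\alpha)$. For $0<\alpha<\beta$ put
$$e_\beta(\alpha)=\max_{i<l}|C_{\beta_i}\cap\alpha|,\qquad L(\alpha,\beta)=\Big\{\max\bigcup_{j\le i}(C_{\beta_j}\cap\alpha):i<l\Big\}.$$
Also put $e_\beta(0)=0$ and $L(0,\beta)=\emptyset$. Let $\operatorname{osc}(\alpha,\beta)$ be the number of pairs $\xi<\xi'$ of consecutive elements of $L(\alpha,\beta)$ such that $e_\alpha(\xi)\le e_\beta(\xi)$ and $e_\alpha(\xi')>e_\beta(\xi')$.

**Theorem 2.1** (Moore [Mo, Theorem 4.3]). *Let $\mathcal A\subseteq[\omega_1]^p$ and $\mathcal B\subseteq[\omega_1]^q$ be uncountable families, each consisting of pairwise disjoint sets, and let $0<M<\omega$. Then there are $a\in\mathcal A$ and $b_0,\dots,b_{M-1}\in\mathcal B$ such that for all $v<M$, $\alpha\in a$ and $j<q$ we have $a<b_v$ and*
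$$\operatorname{osc}(\alpha,b_v(j))=\operatorname{osc}(\alpha,b_0(j))+v .$$

We also need the following standard fact.

**Lemma 2.2.** *For each $\delta<\omega_1$ there are only countably many functions $\operatorname{osc}(\cdot,\beta)\restriction\delta$ with $\delta\le\beta<\omega_1$.*

*Proof.* We may assume $\delta>0$. Let $\beta_0>\dots>\beta_l$ be the walk from $\beta$ to $\delta$, and call $(C_{\beta_i}\cap\delta)_{i<l}$ the code of $\beta$. It is a finite sequence of finite subsets of $\delta$, so there are countably many codes.

Let $0<\alpha<\delta$. The walk from $\beta$ to $\alpha$ follows the walk to $\delta$ up to the first $i<l$ with $C_{\beta_i}\cap[\alpha,\delta)\neq\emptyset$, and then steps to the minimum of this set. If there is no such $i$, it passes through $\delta$. In either case it continues from an ordinal $\le\delta$ determined by $\alpha$ and the code.

Hence the code determines the sequence of sets $C_\gamma\cap\alpha$ along the walk from $\beta$ to $\alpha$. It therefore determines $e_\beta\restriction\delta$ and $L(\cdot,\beta)\restriction\delta$, and with them $\operatorname{osc}(\cdot,\beta)\restriction\delta$. ∎

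### 2.3. The fallback functions

**Proposition 2.3.** *Let $\Sigma$ be a nonempty countable set. There are functions $g_n:[\omega_1]^2\to\Sigma$, $n<\omega$, with the following properties.*

**(G1)** *If $\alpha<\eta\in B_n(\beta)$, then $g_n(\alpha,\beta)=g_n(\alpha,\eta)$.*

**(G2)** *For each $\delta<\omega_1$, there are only countably many arrays $(g_n(\alpha,\beta))_{n<\omega,\ \alpha<\delta}$ with $\delta\le\beta<\omega_1$.*

**(G3)** *The following holds in $V$ and in every ccc extension of $V$. Let $\sigma\in\Sigma$ and $N<\omega$, and let $I$ be uncountable. Let $a_\nu$ $(\nu\in I)$ be pairwise disjoint nonempty finite subsets of $\omega_1$, and let $\gamma_\nu$ $(\nu\in I)$ be distinct countable ordinals. Then there are $\nu,\mu\in I$ such that every $\alpha\in a_\nu$ satisfies*
$$\alpha<\gamma_\mu,\qquad\alpha\notin B_N(\gamma_\mu),\qquad g_n(\alpha,\gamma_\mu)=\sigma\ \text{ for all }n\le N.$$

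*Proof.* Choose reals $\theta_{\alpha,n}$ ($\alpha<\omega_1$, $n<\omega$) which together with $1$ are linearly independent over $\mathbb Q$. Choose pairwise disjoint nonempty open arcs $J_\sigma$ ($\sigma\in\Sigma$) with rational endpoints in $\mathbb T=\mathbb R/\mathbb Z$. Let $h:\mathbb T\to\Sigma$ take the value $\sigma$ on $J_\sigma$ and a fixed value outside these arcs. Define
$$g_n(\alpha,\beta)=h\big(\theta_{\alpha,n}\cdot\operatorname{osc}(\alpha,w_n(\alpha,\beta))\bmod 1\big).$$
Property (G1) follows from (2).

For (G2), let $\beta\ge\delta$ and choose $l$ with $\delta\in B_l(\beta)$. If $n\geq l$ and $\alpha<\delta$, then $g_n(\alpha,\beta)=g_n(\alpha,\delta)$ by (G1). For $n<l$ put $\eta_n=\min(B_n(\beta)\setminus\delta)$. For $\alpha<\delta$, the ordinal $w_n(\alpha,\beta)$ is the least element of $B_n(\beta)\cap\delta$ above $\alpha$ if there is one, and is $\eta_n$ otherwise. So the array of $\beta$ is determined by the finite sequence
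$$\big(B_n(\beta)\cap\delta,\ \operatorname{osc}(\cdot,\eta_n)\restriction\delta\big)_{n<l}.$$
By Lemma 2.2 there are countably many such sequences.

For (G3), note that a ccc extension preserves $\omega_1$ and the stated properties of $\rho$, the $C_\beta$ and the $\theta_{\alpha,n}$. It also computes the same functions $\operatorname{osc}$ and $g_n$ from them. The following argument therefore works in any such extension.

By the $\Delta$-system lemma and the pigeonhole principle, shrink $I$ to an uncountable set on which the following hold.

* The sets $B_N(\gamma_\nu)$ form a $\Delta$-system with root $D$.
* The sets $b_\nu=B_N(\gamma_\nu)\setminus D$ are nonempty and have a common size, and the $a_\nu$ have a common size.
* $D<a_\nu$ and $D<b_\nu$. In particular, $\gamma_\nu\in b_\nu$.
* For each $n\le N$ there is $j_n$, independent of $\nu$, with $\min(B_n(\gamma_\nu)\setminus D)=b_\nu(j_n)$.

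Then
$$D<\alpha<b_\mu\ \Longrightarrow\ \alpha\notin B_N(\gamma_\mu)\ \text{ and }\ w_n(\alpha,\gamma_\mu)=b_\mu(j_n)\text{ for all }n\le N.\tag{3}$$

By Kronecker's theorem, the nonnegative integer multiples of $\vec\theta_\nu=(\theta_{\alpha,n})_{\alpha\in a_\nu,\,n\le N}$ are dense in the torus $\mathbb T^{a_\nu\times(N+1)}$. By compactness there is $M<\omega$ such that for every point $\vec x$ of this torus there is $v<M$ for which all coordinates of $\vec x+v\vec\theta_\nu$ lie in $J_\sigma$. Shrink $I$ again so that one $M$ works for all $\nu$.

Theorem 2.1 gives $\nu,\mu_0,\dots,\mu_{M-1}\in I$ such that $a_\nu<b_{\mu_v}$ and
$$\operatorname{osc}(\alpha,b_{\mu_v}(j_n))=\operatorname{osc}(\alpha,b_{\mu_0}(j_n))+v$$
for all $\alpha\in a_\nu$, $n\le N$ and $v<M$. Apply the choice of $M$ to the point with coordinates $\theta_{\alpha,n}\cdot\operatorname{osc}(\alpha,b_{\mu_0}(j_n))$. We obtain $v<M$ such that
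$$\theta_{\alpha,n}\cdot\operatorname{osc}(\alpha,b_{\mu_v}(j_n))\bmod1\ \in J_\sigma\qquad(\alpha\in a_\nu,\ n\le N).$$
By (3), $\nu$ and $\mu=\mu_v$ are as required. ∎

## 3. The colouring

Throughout Sections 3 and 4, fix integers $k,t\ge1$, a poset $R$, a sequence $(r_\xi)_{\xi<\omega_1}$ in $R$, and a stationary set $W\subseteq\omega_1$. Call $X\subseteq\omega_1$ *centered* if every finite subset of $\{r_\xi:\xi\in X\}$ has a lower bound in $R$. We assume that
$$\text{no stationary subset of }W\text{ is centered.}\tag{H}$$
No chain condition on $R$ is needed until Section 5.

For an integer $q\geq 1$, call $X\subseteq\omega_1$ *$q$-thin* if it is a union of at most $q$ centered sets. Subsets of $q$-thin sets are $q$-thin.

**Lemma 3.1.** *For every $q$, every stationary $X\subseteq W$ has a finite subset that is not $q$-thin.*

*Proof.* Otherwise, by compactness of $q^X$, the set $X$ is itself a union of $q$ centered sets. One of them is stationary, contrary to (H). ∎

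For finite $E\subseteq\omega_1$ and $n,j<\omega$ put
$$E[n]=\bigcup_{\beta\in E}B_n(\beta),\qquad E[n,j]=\{\zeta\in E[n]:\pi_n(\zeta)=j\}.$$
Call $E$ *$q$-good* if every $E[n,j]$ is $q$-thin.

We have $(E\cup F)[n,j]=E[n,j]\cup F[n,j]$. So subsets of $q$-good sets are $q$-good, and the union of a $q$-good set and a $q'$-good set is $(q+q')$-good. Moreover,
$$E\subseteq B_m(\gamma)\text{ and }n\ge m\ \Longrightarrow\ |E[n,j]|\le1,\tag{4}$$
because then $E[n]\subseteq B_n(\gamma)$, and $\pi_n$ is injective on this set. In particular, singletons are $1$-good.

### Instructions and states

An *instruction* is a triple $\sigma=(d,i,(M_n)_{n\le d})$, where $d<\omega$, $i\in\{0,\dots,k\}$, and each $M_n$ is a finite subset of $\omega$. We call $i$ the *colour* of $\sigma$. For $n<\omega$ and $\eta<\omega_1$, say that $\sigma$ is *valid at $(n,\eta)$* if both of the following hold.

**(V1)** $n\le d$ and $\pi_d(\eta)\in M_n$.

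**(V2)** The set $\{\zeta\in B_d(\eta):\pi_d(\zeta)\in M_n\text{ and }\pi_n(\zeta)=\pi_n(\eta)\}$ is $t$-thin.

The set $\Sigma$ of instructions is countable. Fix functions $g_n:[\omega_1]^2\to\Sigma$ as in Proposition 2.3. Let $*$ be an extra symbol, which is valid nowhere.

For $\alpha<\beta$ define the *states* $S_n(\alpha,\beta)\in\Sigma\cup\{*\}$ by
$$
S_n(\alpha,\beta)=
\begin{cases}
*&\text{if }\alpha\in B_n(\beta),\\
S_{n+1}(\alpha,\beta)&\text{if }\alpha\notin B_n(\beta)\text{ and }S_{n+1}(\alpha,\beta)\text{ is valid at }(n,w_n(\alpha,\beta)),\\
g_n(\alpha,\beta)&\text{otherwise.}
\end{cases}
$$
Since $\alpha\in B_n(\beta)$ for all large $n$, this is a finite downward recursion. Define
$$c:[\omega_1]^2\to\{0,\dots,k\}$$
by letting $c(\alpha,\beta)$ be the colour of $S_0(\alpha,\beta)$, or $0$ if $S_0(\alpha,\beta)=*$.

**Lemma 3.2.** *If $\alpha<\eta\in B_n(\beta)$, then $S_n(\alpha,\beta)=S_n(\alpha,\eta)$.*

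*Proof.* Let $l\ge n$, so that $\eta\in B_l(\beta)$. By (1), $\alpha\in B_l(\beta)$ if and only if $\alpha\in B_l(\eta)$. By (2) and (G1), $w_l(\alpha,\beta)=w_l(\alpha,\eta)$ and $g_l(\alpha,\beta)=g_l(\alpha,\eta)$. So the two recursions coincide at all levels $l\ge n$. ∎

Each $t$-good set has an instruction that survives down to level $0$. To define it, suppose that $E$ is finite and nonempty, $E\subseteq B_m(\max E)$, and $i\le k$. Put
$$\sigma(E,m,i)=\big(m,\ i,\ (M_n)_{n\le m}\big),\qquad\text{where }M_n=\{\pi_m(\zeta):\zeta\in E[n]\}.$$

**Lemma 3.3.** *Let $E,m,i$ be as above, with $E$ $t$-good. If $\alpha<\beta\in E$ and $S_m(\alpha,\beta)=\sigma(E,m,i)$, then $c(\alpha,\beta)=i$.*

*Proof.* Write $\sigma=\sigma(E,m,i)$ and $B=B_m(\max E)$. We first show that $\sigma$ is valid at $(n,\eta)$ whenever $n\le m$ and $\eta\in E[n]$.

Condition (V1) is immediate. By (1), both $E[n]$ and $B_m(\eta)$ are subsets of $B$, and $\pi_m$ is injective on $B$. So any $\zeta\in B_m(\eta)$ with $\pi_m(\zeta)\in M_n$ belongs to $E[n]$. The set in (V2) is therefore contained in $E[n,\pi_n(\eta)]$, which is $t$-thin.

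Since $S_m(\alpha,\beta)\neq*$, we have $\alpha\notin B_n(\beta)$ for all $n\le m$. Also $w_n(\alpha,\beta)\in B_n(\beta)\subseteq E[n]$. By downward induction, $S_n(\alpha,\beta)=\sigma$ for all $n\le m$. Hence $c(\alpha,\beta)=i$. ∎

The next lemma is the key point. It bounds the set on which an uncontrolled instruction can survive.

**Lemma 3.4.** *Let $m\le N$ and $\sigma\in\Sigma$. Let $\emptyset\ne Y\subseteq B_N(\gamma)$, and suppose that $\alpha<Y$ and $\alpha\notin B_N(\gamma)$. Assume that $\pi_m$ is constant on $Y$, and that every $y\in Y$ satisfies*
$$w_m(\alpha,y)=y\qquad\text{and}\qquad g_n(\alpha,y)=\sigma\ \text{ for all }m\le n\le N.$$
*Then $Z=\{y\in Y:S_m(\alpha,y)\ne\sigma\}$ is $t$-thin.*

*Proof.* We may assume $Z\neq\emptyset$. Let $\tau=S_N(\alpha,\gamma)$. By Lemma 3.2, $S_N(\alpha,y)=\tau$ for all $y\in Y$.

Fix $y\in Z$. For $n\le N$ we have $B_n(y)\subseteq B_N(\gamma)$, so $\alpha\notin B_n(y)$. Thus if $m\le n\le N$ and $S_n(\alpha,y)\ne\sigma=g_n(\alpha,y)$, the second case of the recursion applies. That is, $S_n(\alpha,y)=S_{n+1}(\alpha,y)$, and this state is valid at $(n,w_n(\alpha,y))$.

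By upward induction from $n=m$, this happens for every $n$ with $m\le n\le N$. All these states therefore equal $\tau$. In particular, $\tau$ is valid both at $(N,w_N(\alpha,y))$ and at $(m,y)$.

So $\tau$ is an instruction, say $\tau=(d,i,(M_n)_{n\le d})$. By (V1), $d\ge N$, and $\pi_d(y)\in M_m$ for every $y\in Z$. Let $z=\max Z$. By (1), $Z\subseteq B_N(z)\subseteq B_d(z)$. Hence
$$Z\subseteq\{\zeta\in B_d(z):\pi_d(\zeta)\in M_m\text{ and }\pi_m(\zeta)=\pi_m(z)\}.$$
The set on the right is $t$-thin by (V2) at $(m,z)$. ∎

## 4. Monochromatic rectangles

**Theorem 4.1.** *Let $E_\xi$ $(\xi<\omega_1)$ be pairwise disjoint nonempty $t$-good sets. Let $s_\xi$ $(\xi<\omega_1)$ be elements of a powerfully ccc poset $K$, and let $i\le k$. Then there are $x,y<\omega_1$ such that $E_x<E_y$, the conditions $s_x$ and $s_y$ are compatible, and $c(\alpha,\beta)=i$ for all $\alpha\in E_x$ and $\beta\in E_y$.*

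*Proof.* **Step 1: thinning.** Passing to a subsequence and reindexing, we may assume that all $E_\xi$ have the same size $e$ and that $E_\xi<E_\eta$ for $\xi<\eta$. Then $\xi\le\min E_\xi$ for all $\xi$.

For $\xi\in W$ choose $m_\xi$ with $\{\xi\}\cup E_\xi\subseteq B_{m_\xi}(\max E_\xi)$. By the countability of $\Sigma$ and Fodor's lemma, there are a stationary $W_0\subseteq W$, an integer $m$, an instruction $\sigma$ and a finite set $D$ such that for all $\xi\in W_0$,
$$m_\xi=m,\qquad\sigma(E_\xi,m,i)=\sigma,\qquad B_m(\xi)\cap\xi=D.$$
Consequently, for all $\xi\in W_0$,
$$D<E_\xi,\qquad\pi_m(\xi)=|D|+1,\qquad w_m(\alpha,\xi)=\xi\ \text{ whenever }D<\alpha<\xi.\tag{5}$$
By (1) we also have
$$\xi\in B_m(\beta)\quad\text{for all }\xi\in W_0\text{ and }\beta\in E_\xi.\tag{6}$$

**Step 2: finite configurations.** We claim that for every $\varepsilon<\omega_1$ there are $x\in W_0$ above $\varepsilon$, an ordinal $\delta$, and a finite set $Y\subseteq W_0$ such that $E_x<\delta<Y$ and:

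* **(a)** $s_x$ is compatible with $s_y$ for each $y\in Y$;
* **(b)** $g_n(\alpha,y)=g_n(\alpha,y')$ for all $y,y'\in Y$, $\alpha<\delta$ and $n<\omega$;
* **(c)** $Y$ is not $te$-thin.

To see this, take a maximal set $X\subseteq W_0\setminus(\varepsilon+1)$ such that the $s_x$, $x\in X$, are pairwise incompatible. Then $X$ is countable, and every $s_y$ with $y\in W_0\setminus(\varepsilon+1)$ is compatible with some $s_x$, $x\in X$. So there is $x\in X$ such that $s_x$ is compatible with $s_y$ for stationarily many $y\in W_0$.

Put $\delta=\max E_x+1$. By (G2), stationarily many of these $y$ lie above $\delta$ and have the same array $(g_n(\alpha,y))_{n<\omega,\alpha<\delta}$. Lemma 3.1 gives a finite set $Y$ of such $y$ satisfying (c). This proves the claim.

Recursively choose such triples $(x_\nu,\delta_\nu,Y_\nu)$, $\nu<\omega_1$, with $Y_\nu<x_\mu$ whenever $\nu<\mu$. Put $\gamma_\nu=\max Y_\nu$. Passing to a subsequence, we may assume that there are $p<\omega$ and $N\ge m$ such that
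$$|Y_\nu|=p\quad\text{and}\quad Y_\nu\subseteq B_N(\gamma_\nu)\qquad\text{for all }\nu.$$
By (a), choose $u_\nu\in K^p$ such that $u_\nu(j)$ is below both $s_{x_\nu}$ and $s_{Y_\nu(j)}$ for each $j<p$.

**Step 3: prescribing the fallback instructions.** Since $K^p$ is ccc, some condition forces that $I=\{\nu:u_\nu\in\dot G\}$ is uncountable. Indeed, otherwise the ccc would give a single $\nu_0<\omega_1$ such that $I\subseteq\nu_0$ is forced, whereas $u_{\nu_0}$ forces $\nu_0\in I$.

In an extension below such a condition, apply (G3) to the sets $E_{x_\nu}$ and the ordinals $\gamma_\nu$, for $\nu\in I$. We obtain $\nu,\mu<\omega_1$ such that $u_\nu$ and $u_\mu$ are compatible and every $\alpha\in E_{x_\nu}$ satisfies
$$\alpha<\gamma_\mu,\qquad\alpha\notin B_N(\gamma_\mu),\qquad g_n(\alpha,\gamma_\mu)=\sigma\ \text{ for all }n\le N.\tag{7}$$
These properties of the pair $(\nu,\mu)$ are absolute, so such a pair exists in $V$. Fix one and put $x=x_\nu$.

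Since $x_\nu\le\min E_{x_\nu}<\gamma_\mu$, we have $\nu\le\mu$. Hence
$$D<E_x<\delta_\nu\le\delta_\mu<Y_\mu.$$

**Step 4: choosing $y$.** Let $\alpha\in E_x$. By (7) and (b), $g_n(\alpha,y)=\sigma$ for all $y\in Y_\mu$ and $n\le N$. Together with (5) and (7), this verifies the hypotheses of Lemma 3.4 for $Y=Y_\mu$ and $\gamma=\gamma_\mu$. Therefore
$$Z_\alpha=\{y\in Y_\mu:S_m(\alpha,y)\ne\sigma\}$$
is $t$-thin. Since $|E_x|=e$, condition (c) gives an ordinal
$$y\in Y_\mu\setminus\bigcup_{\alpha\in E_x}Z_\alpha .$$

We have $E_x<y\le\min E_y$. If $\alpha\in E_x$ and $\beta\in E_y$, then (6) and Lemma 3.2 give
$$S_m(\alpha,\beta)=S_m(\alpha,y)=\sigma=\sigma(E_y,m,i).$$
So $c(\alpha,\beta)=i$ by Lemma 3.3.

Finally, write $y=Y_\mu(j)$. The conditions $u_\nu(j)\le s_x$ and $u_\mu(j)\le s_y$ are compatible, so $s_x$ and $s_y$ are compatible. ∎

*Remark.* If the $r_\xi$ are pairwise incompatible, then (H) holds trivially, and every set of size at most $t$ is $t$-good. In this case Theorem 4.1 gives a ZFC colouring with monochromatic rectangles for blocks of bounded size, as first obtained by Peng and Wu [PW1]. We now use it when $R$ is powerfully ccc. In that case good sets can be amalgamated.

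## 5. Proofs of the main results

### Proof of Theorem B

Let $R$ be powerfully ccc, and let $W$ and $(r_\xi)_{\xi\in W}$ witness that $R$ does not have stationary precaliber $\omega_1$. Choose $r_\xi\in R$ arbitrarily for $\xi\notin W$. Then (H) holds. Given $k\ge1$, put $t=2k$, and let $c$ be the colouring of Section 3.

**Lemma 5.1.** *Let $F_\xi$ $(\xi<\omega_1)$ be $2$-good sets. There are an uncountable $I\subseteq\omega_1$, a finite power $K$ of $R$, and $s_\xi\in K$ $(\xi\in I)$ such that $F_\xi\cup F_\eta$ is $2$-good whenever $\xi,\eta\in I$ and $s_\xi,s_\eta$ are compatible.*

*Proof.* Choose an uncountable $I$ and an integer $m$ such that each $F_\xi$, $\xi\in I$, is contained in some set $B_m(\gamma)$. Shrink $I$ so that the finite set
$$J=\{(n,j):n<m,\ F_\xi[n,j]\neq\emptyset\}$$
does not depend on $\xi\in I$.

For $(n,j)\in J$ write $F_\xi[n,j]=X_\xi^{n,j,0}\cup X_\xi^{n,j,1}$ with both pieces centered. For $v<2$ let $s_\xi(n,j,v)\in R$ be a lower bound of $\{r_\zeta:\zeta\in X^{n,j,v}_\xi\}$. This defines $s_\xi\in K=R^{J\times2}$.

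Suppose that $s_\xi$ and $s_\eta$ are compatible, and consider the set
$$(F_\xi\cup F_\eta)[n,j]=F_\xi[n,j]\cup F_\eta[n,j].$$
If $(n,j)\in J$, it is the union of the two centered sets $X_\xi^{n,j,v}\cup X_\eta^{n,j,v}$, $v<2$. If $n<m$ and $(n,j)\notin J$, it is empty. If $n\ge m$, it has at most two elements by (4). In every case it is $2$-thin. ∎

For $i\le k$ let
$$Q_i=\{F\in[\omega_1]^{<\omega}:F\text{ is $2$-good and }c(\alpha,\beta)\ne i\text{ for all }\alpha<\beta\text{ in }F\},$$
ordered by reverse inclusion. Each $Q_i$ contains all singletons.

**The product $Q_0\times\dots\times Q_k$ is not ccc.** For $\alpha<\beta$, the conditions $(\{\alpha\},\dots,\{\alpha\})$ and $(\{\beta\},\dots,\{\beta\})$ are incompatible in coordinate $c(\alpha,\beta)$.

**Every product $Q_{i_1}\times\dots\times Q_{i_k}$ of $k$ factors, with repetitions allowed, is ccc.** Let $(F^1_\xi,\dots,F^k_\xi)$, $\xi<\omega_1$, be distinct conditions, and put $U_\xi=F^1_\xi\cup\dots\cup F^k_\xi$.

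Passing to a subsequence, we may assume that the $U_\xi$ form a $\Delta$-system with root $U$, that each $F^l_\xi\cap U$ is independent of $\xi$, and that the sets $E_\xi=U_\xi\setminus U$ are nonempty. Each $E_\xi$ is contained in a union of $k$ sets that are $2$-good, so it is $t$-good.

Apply Lemma 5.1 successively to the $k$ coordinates and reindex. We obtain a finite power $K$ of $R$ and conditions $s_\xi\in K$ such that, if $s_\xi$ and $s_\eta$ are compatible, then $F^l_\xi\cup F^l_\eta$ is $2$-good for every $l$. The poset $K$ is powerfully ccc.

Choose $i\in\{0,\dots,k\}\setminus\{i_1,\dots,i_k\}$. By Theorem 4.1 there are $x,y$ such that $E_x<E_y$, the conditions $s_x,s_y$ are compatible, and $c$ has constant value $i$ on $E_x\times E_y$.

For each $l$, the set $F^l_x\cup F^l_y$ is $2$-good. A pair from this set that is contained in neither $F^l_x$ nor $F^l_y$ has one element in $E_x$ and the other in $E_y$. It therefore has colour $i\ne i_l$. So $F^l_x\cup F^l_y\in Q_{i_l}$ for every $l$, and the conditions with indices $x$ and $y$ are compatible.

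Now let $P$ be the disjoint sum of $Q_0,\dots,Q_k$, with different summands incomparable. Then $|P|=\aleph_1$. The power $P^k$ is a finite disjoint sum of products of $k$ factors, so it is ccc. One summand of $P^{k+1}$ is $Q_0\times\dots\times Q_k$, so $P^{k+1}$ is not ccc. ∎

### Proof of Theorem A

The implication (1)⇒(2) is [Kr, Proposition 5.4]. The implications (2)⇒(3)⇒(4) and (5)⇒(6) are immediate. The implication (4)⇒(5) is the standard fact that the product of a Knaster poset and a ccc poset is ccc. The equivalence of (6) and (7) is also standard: pass from a space to its poset of nonempty open sets, and from a poset to the Stone space of its Boolean completion.

It remains to prove (6)⇒(1). Assume (6). If $R$ is ccc, then $R^{2^n}$ is ccc for every $n$ by induction, so $R$ is powerfully ccc. If some ccc poset failed to have stationary precaliber $\omega_1$, then Theorem B with $k=1$ would give a ccc poset whose square is not ccc. This contradicts (6).

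So every ccc poset has stationary precaliber $\omega_1$. In particular, every uncountable ccc poset has an uncountable centered subset. By the theorem of Todorčević and Veličković [TV] stated in the introduction, $\mathrm{MA}_{\aleph_1}$ holds. ∎

### Proof of Corollary C

Let $T$ be an Aronszajn tree with no stationary antichain. Let $R$ be the poset of finite antichains of $T$, ordered by reverse inclusion.

By [BMR], the poset of finite antichains of any tree with no uncountable chain is ccc. Since $R^n$ is the poset of finite antichains of the disjoint union of $n$ copies of $T$, the poset $R$ is powerfully ccc.

As in [Kr, Theorem 4.13], choose $z_\xi\in T$ of height $\xi$ and put $r_\xi=\{z_\xi\}$. If $\{r_\xi:\xi\in X\}$ is centered, then $\{z_\xi:\xi\in X\}$ is an antichain, so $X$ is nonstationary. Thus Theorem B applies. ∎

### Proof of Corollary D

It is well known that forcing with a Suslin tree makes $\mathfrak t=\omega_1$; see [P2, Section 1]. Hence $\mathrm{MA}_{\aleph_1}$ fails in the extension. By Theorem A, so do $\mathscr C^2$ and $\mathscr K_2$. ∎

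*Remark on terminology.* Some authors use a similar symbol for a formally weaker variant of $\mathscr K_2$. That variant asks for uncountable homogeneous sets only for partitions of $[\omega_1]^2$ whose poset of *all* finite homogeneous sets is ccc. We make no claim about it. Our $\mathscr K_2$ is the statement about ccc posets considered in [Kr], [P1] and [P2].
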